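\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\ohne}{\smallsetminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\amp}{\mathrm{amp}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{im}

\newtheorem{maintheorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
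\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{void}[thm]{}
\numberwithin{equation}{section}

\title[The height pairing on threefolds]{Degeneration and generic positivity of the height pairing on threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification: 14G40, 14C25, 14D07, 11G50}

\begin{document}

\begin{abstract}
We study the Beilinson--Bloch height of a primitive homologically trivial one-cycle in an arbitrary family of smooth projective threefolds over a number field. The base may have any dimension. We prove that, on the ample locus of the normal function, this height dominates a Weil height on points of bounded degree. It therefore has the Northcott property, and Beilinson's positivity conjecture holds at all but finitely many such points. Gao and Zhang proved these properties for Gross--Schoen and Ceresa cycles. No conjecture is assumed. The proof rests on a multi-parameter limit formula for the local heights at all places, including those of bad reduction.
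\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Chen \cite{Chen} compares the degeneration of the archimedean height pairing with the geometric height pairing. He points to two goals for such a comparison: an analogue of Silverman's limit theorem, and the positivity of the Beilinson--Bloch height. Over a number field, both require control of the degeneration at the finite places as well. This paper provides that control for all homologically trivial one-cycles on threefolds.

\subsection{The problem}

\begin{void}[Standard setup]\label{setup}
Let $k\subset\overline\Q\subset\C$ be a number field and $S$ a smooth quasi-projective $k$-variety. Let $X\to S$ be a smooth projective family of geometrically connected threefolds, with a relatively ample class $L$. Let $Z\in\CH^2(X)$ be homologically trivial on the fibers. We call $Z$ \textbf{primitive} if the zero-cycles $L\cdot Z_s$ have torsion image in the Albanese variety. Put
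\[
h_Z(s)\coloneqq\langle Z_s,Z_s\rangle\in\R,\qquad s\in S(\overline\Q).
\]
Here $\langle\,,\rangle$ is the Beilinson--Bloch pairing, normalized to be independent of the field of definition. As in \cite{Kahn,Chen}, it is computed with liftings that are numerically trivial on the special fibers. For threefolds such liftings always exist on an alteration (Corollary \ref{existence}), so $h_Z$ is defined at every point. It agrees with the height of \cite{Bei,Bloch} whenever the cohomologically trivial liftings used there exist.
\end{void}

Beilinson's Hodge index conjecture \cite[\S5]{Bei} predicts that $h_Z(s)>0$ if $Z_s\neq0$ and $L\cdot Z_s=0$ in the rational Chow groups.

\begin{void}[Ample locus]\label{ample}
Let $Z$ be primitive. The curvature $\omega$ of the biextension bundle of $(Z,Z)$ is a semipositive $(1,1)$-form on $S(\C)$ \cite[Theorem 13.1]{Hain}. Consider the analytic germs of positive dimension along which the normal function of $Z$ is flat. Gao and Zhang \cite{GZ1,GZ2} show that their union is Zariski closed. Its complement $S^\amp$ is the \textbf{ample locus}. We use only the following property: if an irreducible subvariety $S'$ meets $S^\amp$, then $\omega^{\dim S'}$ does not vanish identically on $S'$.
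\end{void}

For the Gross--Schoen and Ceresa cycles over the moduli space of curves, Gao and Zhang \cite{GZ1} bound the height from below by a Weil height on the ample locus. They deduce the Northcott property and generic positivity, and they conjecture that these results extend to general families of cycles. Their proof expresses the height through Deligne pairings of canonically metrized line bundles on Jacobians. No such expression is available for a general threefold.

Let $h_S$ be the Weil height of an ample divisor on a projective compactification of $S$. Our main result is the following.

\begin{maintheorem}\label{main}
Let $Z$ be primitive. There is $\eps>0$ such that for every $\delta\geq1$ there is $c_\delta\in\R$ with
\[
h_Z(s)\geq\eps\,h_S(s)-c_\delta
\]
for all $s\in S^\amp(\overline\Q)$ of degree at most $\delta$.
\end{maintheorem}

\begin{cor}\label{northcott}
Only finitely many points of $S^\amp(\overline\Q)$ have bounded degree and $h_Z$ bounded above. In particular, for all but finitely many $s\in S^\amp(\overline\Q)$ of degree at most $\delta$, we have $\langle Z_s,Z_s\rangle>0$, and $Z_s$ has infinite order in the Chow group.
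\end{cor}

\begin{ex}[Lines on quintics]
Let $S$ be generically finite and dominant over the $101$-dimensional moduli space of quintic threefolds, and let $Z$ be the difference of two distinct lines. Its normal function is non-torsion \cite{Gri}. The monodromy is Zariski dense in $\mathrm{Sp}_{204}$ and the period map is generically finite. The rank formula of \cite{GZ1,GZ2} therefore gives $\omega$ the generic rank $\min(101,102)$. So $S^\amp$ is dense, and Corollary \ref{northcott} applies to Griffiths's cycle.
\end{ex}

\begin{rem}[Scope]\label{scope}
Theorem \ref{main} extends to primitive cycles of codimension two on fibers of any dimension $n\geq3$, at all points where admissible liftings exist. Indeed, by the projection formula, $\langle Z_s,L^{n-3}Z_s\rangle$ is then computed on a three-dimensional linear section. Cycles of higher codimension are not treated.

In contrast with \cite{GZ1}, our additive constant depends on $\delta$. This does not affect Corollary \ref{northcott}. Remark \ref{uniform} isolates the source of the dependence.
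\end{rem}

\subsection{The limit of the local heights}

Brosnan and Pearlstein \cite{BP} show that, along a curve, the archimedean pairing grows like a rational multiple of the logarithm of a local parameter. Chen \cite[Conjecture 1.5]{Chen} conjectures that this multiple is the local geometric height. Nakayama \cite{Nak} identifies it with Beilinson's cohomological index. We prove that the same geometric quantity governs the pairing at every place, and in all directions of a higher-dimensional base at once.

\begin{void}
Let $D$ be a strict normal crossing divisor on a regular scheme $\cS$. For $x\in\cS$, let $\pi_i$ ($i\in I(x)$) be local equations of the components of $D$ through $x$. By a \textbf{trait through $x$} we mean a map $s\colon\Spec R\to\cS$, where $R$ is a complete discrete valuation ring with algebraically closed residue field, which sends the closed point to $x$ and the generic point into $(\cS\ohne D)_\Q$. Its \textbf{multiplicity} is the vector $t(s)=(\operatorname{ord}s^*\pi_i)_i$. We write $|t|=\sum t_i$.
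\end{void}

\begin{maintheorem}\label{local}
Let $Z,W$ be families of homologically trivial one-cycles on $X/S$ with disjoint supports. There exist an integral regular scheme $\cS$, projective and flat over $\Z$, a strict normal crossing divisor $D\subset\cS$, and a dominant generically finite map $(\cS\ohne D)_\Q\to S$ with the following properties.
\begin{enumerate}
\item For each $x\in\cS$ there is a unique continuous function $\mu_x$ on the closed cone $\R_{\geq0}^{I(x)}$, homogeneous of degree one, such that the local height along every trait through $x$ is
\[
\langle Z_s,W_s\rangle_R=\mu_x(t(s)).
\]
\item If a point $\xi$ of characteristic zero specializes to $x$, then $\mu_\xi$ is the restriction of $\mu_x$ to the face $\R_{\geq0}^{I(\xi)}$.
\item Suppose that $Z$ is primitive and $W$ is rationally equivalent to $Z$. Uniformly for $s$ near $x\in\cS(\C)$, with $t_i=-\log|\pi_i(s)|$, one has
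\[
\langle Z_s,W_s\rangle_\infty=\mu_x(t)+o(|t|)\qquad\text{as }|t|\to\infty.
\]
\end{enumerate}
\end{maintheorem}

The essential case of (1) and (2) is that of a point $x$ above a prime of bad reduction. There (2) is a $p$-adic counterpart of Chen's conjecture. For a curve $S$ we obtain Silverman's limit formula on points of bounded degree (Corollary \ref{silverman}).

\subsection{The numerical weight complex}

To a semistable degeneration with several parameters we attach a complex built from numerical classes on the strata of one special fiber. This single complex computes the local height along traits of every multiplicity (Proposition \ref{comparison}). The resulting function is a difference of bounded convex functions, and hence continuous up to the boundary. A spectral sequence identifies its boundary values.

Dimension three enters through three classical facts.
\begin{itemize}
\item[(F1)] In dimension at most three, numerical classes satisfy hard Lefschetz and the Hodge--Riemann relations in every characteristic. This is the Hodge index theorem.
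\item[(F2)] In dimension at most two, numerical and homological equivalence agree in every characteristic (Matsusaka).
\item[(F3)] In characteristic zero they also agree in dimension three, by hard Lefschetz and the theorem on $(1,1)$-classes.
\end{itemize}
The weight-monodromy conjecture, which is open for threefolds, is not used.

\begin{rem}[Earlier work]
For one parameter, the use of the weight complex to find admissible liftings is due to Bloch--Gillet--Soul\'e \cite{BGS} and K\"unnemann \cite{Kue}, who assume standard conjectures for the strata. Zhang \cite{Zhang} defines the height on the product of a curve and a surface. Over $\C$, weight complexes with several parameters were studied by Fujisawa \cite{Fuj}. The convexity and continuity of the height jump are treated Hodge-theoretically in \cite{BHJ,BP}, and Song \cite{Song} describes geometric heights by adelic line bundles. Gu \cite{Gu} treats the heights of generalized Ceresa cycles. Our passage from the curvature form to a height inequality follows the strategy of \cite{GZ1}.
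\end{rem}

\subsection{Conventions}

Chow groups have rational coefficients. On regular schemes we use the products and pullbacks with supports of \cite{GS}. For a smooth projective scheme $Y$ over an algebraically closed field, $\Num^j(Y)$ is $\CH^j(Y)$ modulo numerical equivalence. It is zero if $j\notin\Z$. We extend scalars to $\R$ without comment.

\section{The height pairing on threefolds}\label{sec:def}

Let $R$ be a complete discrete valuation ring with algebraically closed residue field and fraction field $F$ of characteristic zero. Let $Z,W$ be homologically trivial one-cycles with disjoint supports on a smooth projective threefold $X/F$.

\begin{defn}
A \textbf{model} of $X$ is a regular scheme $\X$, projective and flat over $R$, with a map $g\colon\X_F\to X$ that is an alteration on each component. This allows finite extensions of $F$. A \textbf{lifting} of $Z$ is an extension of $g^*Z$ supported on the union of the special fiber and the closure of $g^{-1}|Z|$. It is \textbf{admissible} if its intersection number with every surface in the special fiber is zero. If $Z^h,W^h$ are admissible liftings, put
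\[
\langle Z,W\rangle_R\coloneqq\frac{Z^h\cdot W^h}{\deg g}\in\Q .
\]
\end{defn}

Two liftings differ by a vertical cycle. So the value does not depend on the liftings, and $W^h$ may be replaced by any lifting. By the projection formula, admissibility and the value are preserved under pullback to a dominating model. Any two models are dominated by a third \cite{dJ}. Hence the value does not depend on the model.

\begin{void}[Global pairing]
For $X$ over a number field $k$, put
\begin{equation}\label{global}
[k:\Q]\,\langle Z,W\rangle=\sum_{v\nmid\infty}\langle Z,W\rangle_{R_v}\log\#\kappa(v)+\sum_{\tau\colon k\to\C}\langle Z_\tau,W_\tau\rangle_\infty .
\end{equation}
Here $R_v$ is the completed strict henselization at $v$, and $\langle\,,\rangle_\infty$ is the archimedean pairing.

By \cite[Theorem 8.2]{dJ}, an alteration of $X$ has a regular model over a ring of integers which is strictly semistable at every place. Corollary \ref{existence} and Galois averaging provide admissible liftings on it. Up to a degree factor, \eqref{global} is their arithmetic intersection number, that is, the usual Beilinson--Bloch pairing. In particular it depends only on the Chow classes of $Z$ and $W$.
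\end{void}

\section{Semistable families and the numerical weight complex}\label{sec:K}

\begin{void}[Semistable families]\label{semistable}
Let $\T$ be the strict localization of a regular scheme, flat and of finite type over $\Z$, at a geometric point $x$. Let $\pi_i$ ($i\in I$) be part of a regular system of parameters. Put $D_i=\{\pi_i=0\}$ and $D=\sum D_i$.

A projective morphism $f\colon\X\to\T$ of pure relative dimension $n$ is \textbf{semistable} if $f^*D_i=\sum_{j\in J_i}\Y_j$ with regular divisors $\Y_j$, and if locally $\X$ is smooth over
\[
\Bigl\{\prod\nolimits_{j\in\sigma_i}x_j=\pi_i\quad(i\in I)\Bigr\},
\]
where the $x_j$ are equations of those $\Y_j$ that pass through the point in question.

Let $\sigma=(\sigma_i)$ be a tuple of nonempty subsets $\sigma_i\subset J_i$. The intersection $Y_\sigma$ of the corresponding $\Y_j$ with the fiber $Y=\X_x$ is smooth and projective. Its codimension in $Y$ is $|\sigma|\coloneqq\sum_i(\#\sigma_i-1)$. We always assume $n\leq3$, and we fix an ample class $L$.
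\end{void}

\begin{void}
Put $U_\sigma=\bigotimes_i\Q[N_i]/(N_i^{\#\sigma_i})$. Give the monomial $\prod N_i^{e_i}$ the multidegree $a_i=\#\sigma_i-1-2e_i$ and the degree $a=\sum a_i$. Define
\[
K^{m,a}=\bigoplus_\sigma U_\sigma^a\otimes\Num^{(m-|\sigma|)/2}(Y_\sigma).
\]
The operators $L$ and $N_i$ have bidegrees $(2,0)$ and $(0,-2)$. We write $N(t)=\sum t_iN_i$.

A class $c\in\CH^j(\X)$ restricts to the strata with $|\sigma|=0$. This defines an element $c^\flat\in K^{2j,0}$ killed by all $N_i$.
\end{void}

Recall that a \textbf{polarized Lefschetz module} is a finite-dimensional real representation of a product of copies of $\mathfrak{sl}_2$, with an invariant form that is definite, with the standard signs, on the primitive parts. We use the following lemma of Deligne and Saito; see \cite[\S4.2]{Sai} and \cite[\S4]{GN}.

\begin{lem}\label{DS}
Let $(K,L,N,\psi)$ be a bigraded polarized Lefschetz module. Let $d$ be a differential of bidegree $(1,-1)$ which commutes with $L$ and $N$ and is self-adjoint up to sign. Then the harmonic elements form a subrepresentation which maps isomorphically onto $H(K,d)$. In particular $H(K,d)$ is a polarized Lefschetz module.
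\end{lem}

The next two propositions are proved in Section \ref{sec:nearby}.

\begin{prop}\label{complex}
There are anticommuting differentials $d_i$ on $K$ and a perfect pairing $\psi\colon K^{m,a}\times K^{2n-m,-a}\to\Q$ with the following properties.
\begin{enumerate}
\item The map $d_i$ is the usual differential of the weight spectral sequence, acting on the index $\sigma_i$. It is a signed sum of restriction and Gysin maps. It raises $m$ and lowers $a_i$ by one, commutes with $L$ and all $N_j$, and kills every $c^\flat$.
\item The pairing $\psi$ is a signed sum of the intersection pairings on the $Y_\sigma$. It pairs opposite multidegrees, and each $d_i$ is self-adjoint up to sign.
\item $(K,L,(N_i)_i,\psi)$ is a polarized Lefschetz module. So is $(K,L,N(t),\psi)$ for all $t\in\R^I_{>0}$.
\end{enumerate}
\end{prop}

We call $K$, with $d=\sum d_i$, the \textbf{numerical weight complex}. Its cohomology is denoted by $H^{m,a}$. For $n=3$, the forms $\psi(N_i\,\cdot,\cdot)$ on $K^{3,1}$ are symmetric.

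\begin{prop}\label{comparison}
Let $s$ be a trait through $x$ of multiplicity $t$. There is a projective modification $\X'\to\X\times_\T\Spec R$, an isomorphism on the generic fiber, with $\X'$ strictly semistable over $R$. Let $\rho\colon\X'\to\X$ be the projection and $K'$ the numerical weight complex of $\X'/R$.
\begin{enumerate}
\item There is an isomorphism $H(K)\cong H(K')$ sending $[c^\flat]$ to $[(\rho^*c)^\flat]$.
\item Let $n=3$ and $Z,W\in\CH^2(\X)$. Suppose that $Z^\flat=dy$ and $W^\flat=dy'$, and that $N(t)y$ is exact. Then there is a vertical cycle $V$ on $\X'$ such that $\rho^*Z-V$ is admissible, and
\[
V\cdot\rho^*W=\pm\psi(N(t)y,y').
\]
\end{enumerate}
\end{prop}

The sign in (2) depends only on conventions, and we absorb it into $\psi$. This is harmless, since we use only that certain forms are definite.

\begin{lem}\label{exact}
If $c\in\CH^j(\X)$ is homologically trivial on the generic fiber, then $c^\flat$ is exact.
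\end{lem}

\begin{proof}
The class $c$ is homologically trivial on all smooth fibers. By Proposition \ref{comparison}(1) we may therefore assume that $\X$ is strictly semistable over a trait. Put $m=2n-2j$. It suffices to show that $c^\flat$ is orthogonal to $H^{m,0}$.

By Lemma \ref{DS}, $H^{m,0}=\ker N\oplus NH^{m,2}$. The second summand is orthogonal to $c^\flat$ because $Nc^\flat=0$. A class in the first summand has a harmonic representative killed by $N$. Such an element of $K^{m,0}$ is a family of classes $b_e\in\Num^{n-j}(Y_e)$ on the components $Y_e$ of $Y$ which agree on the double intersections.

Represent the $b_e$ by cycles. The double intersections have dimension at most two, so by (F2) the $\ell$-adic classes of these cycles also agree there. The Mayer--Vietoris spectral sequence of $Y$ degenerates at $E_2$ for reasons of weight. Hence the $b_e$ come from a class
\[
b\in H^m(Y,\Q_\ell(n-j))=H^m(\X,\Q_\ell(n-j)).
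\]
Now $\sum_e c\cdot b_e$ is the trace of $c\cup b$ on $Y$. It equals the trace on the geometric generic fiber, which is zero.
\end{proof}

\begin{void}[The correction term]
From now on let $n=3$, and let $Z,W\in\CH^2(\X)$ be homologically trivial on the generic fiber. By Lemma \ref{exact} we may choose $y_0,y_0'\in K^{3,1}$ with $dy_0=Z^\flat$ and $dy_0'=W^\flat$. The elements $N_iy_0$ and $N_iy_0'$ are closed. Put
\[
\alpha(t)=[N(t)y_0],\qquad\alpha'(t)=[N(t)y_0']\qquad\text{in }H^{3,-1}.
\]
For $t\in\R^I_{>0}$ the map $N(t)\colon H^{3,1}\to H^{3,-1}$ is bijective by Lemma \ref{DS}. Subtract from $y_0$ a cocycle representing $N(t)^{-1}\alpha(t)$. We obtain $y$ with $dy=Z^\flat$ and $N(t)y$ exact. Define
\begin{equation}\label{energy}
\E_x(t)\coloneqq\psi(N(t)y,y_0')=\psi(N(t)y_0,y_0')-\psi\bigl(\alpha'(t),N(t)^{-1}\alpha(t)\bigr).
\end{equation}
This function is homogeneous of degree one. It does not depend on the choices, because $N(t)y$ is exact and $y$ is unique up to a coboundary.
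\end{void}

\begin{cor}\label{existence}
On a strictly semistable model of a threefold, every homologically trivial one-cycle has an admissible lifting.
\end{cor}

\begin{proof}
The preceding constructions apply verbatim with a trait as the base. Use the element $y$ and Proposition \ref{comparison}(2), with $t=1$ and $\X'=\X$.
\end{proof}

\begin{cor}\label{formula}
Suppose that $Z$ and $W$ are classes with supports that are disjoint over $\T\ohne D$. Write $f_*(Z\cdot W)=\sum c_iD_i$. For every trait $s$ through $x$ of multiplicity $t$,
\[
\langle Z_s,W_s\rangle_R=\sum c_it_i-\E_x(t).
\]
\end{cor}

\begin{proof}
By base change and the projection formula, $\rho^*Z\cdot\rho^*W=\sum c_it_i$. By Proposition \ref{comparison}(2), passing to an admissible lifting subtracts $\E_x(t)$.
\end{proof}

\section{Convexity of the local height}\label{sec:convex}

We keep the notation of Section \ref{sec:K}. To study $\E_x$ near a face of the cone, we separate the parameters into two groups.

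\begin{void}
Let $I=I_1\sqcup I_2$ and fix $t^{(\nu)}\in\R_{>0}^{I_\nu}$ for $\nu=1,2$. In this section and the next, $N_\nu$ stands for $N(t^{(\nu)})$, and $\alpha_\nu$ for $\alpha(t^{(\nu)})$. Likewise $d_\nu$ and $a_\nu$ stand for the sums of the $d_i$ and of the $a_i$ over $I_\nu$.

Filter $K$ by the subcomplexes $F_j=\{a_1\leq j\}$, and give $H$ the induced filtration. Note that
\begin{equation}\label{orth}
\psi(F_j,F_{j'})=0\qquad\text{if }j+j'<0.
\end{equation}
The associated spectral sequence has $E_1=H(K,d_2)$ and $E_2=H(E_1,d_1)$.
\end{void}

\begin{lem}\label{degeneration}
The spectral sequence degenerates at $E_2$, and $\gr^FH$ is a polarized Lefschetz module for $(L,N_1,N_2)$. In particular
\begin{equation}\label{strict}
dK\cap F_j\subset d(F_{j+1}).
\end{equation}
\end{lem}

\begin{proof}
The differential $d_2$ commutes with the copy of $\mathfrak{sl}_2$ attached to $N_1$, and $d_1$ commutes with the copy attached to $N_2$. Apply Lemma \ref{DS} first to $d_2$ and then to $d_1$, each time on the multiplicity spaces of the commuting copy. It follows that $E_2$ is a polarized Lefschetz module for $(L,N_1,N_2)$.

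For $r\geq2$, the differential of $E_r$ commutes with $N_2$ and raises $a_2$ by $r-1>0$. By induction $E_r=E_2$. An $N_2$-primitive element with $a_2=j$ is killed by $N_2^{j+1}$, whereas $N_2^{j+1}$ is injective in degrees $a_2>j$. So the differential vanishes on primitive elements, and hence everywhere. The inclusion \eqref{strict} is a restatement of the degeneration at $E_2$.
\end{proof}

\begin{lem}\label{scaling}
Let $j\in\{0,1\}$. Let $\beta_1,\beta_1'\in F_{j-2}H^{3,-1}$ and $\beta_2,\beta_2'\in F_jH^{3,-1}$. Then, as $\eps\to0$,
\[
\psi\bigl(\beta_1'+\eps\beta_2',\ (N_1+\eps N_2)^{-1}(\beta_1+\eps\beta_2)\bigr)=O(\eps^{1-j}).
\]
\end{lem}

\begin{proof}
Split the filtration $F$, and let $g$ act by $\eps^{-l/2}$ on the $l$-th piece. The operator $N_1$ lowers $F$ by two and $N_2$ preserves $F$. Hence
\[
g(N_1+\eps N_2)g^{-1}=\eps\bigl(\gr N_1+\gr N_2+O(\eps^{1/2})\bigr).
\]
By Lemma \ref{degeneration}, $\gr N_1+\gr N_2$ maps $\gr H^{3,1}$ bijectively onto $\gr H^{3,-1}$. The vectors $g(\beta_1+\eps\beta_2)$ and $g(\beta_1'+\eps\beta_2')$ are $O(\eps^{1-j/2})$. The form $\psi(g^{-1}\cdot,g^{-1}\cdot)$ stays bounded by \eqref{orth}. Multiplying these estimates gives the claim.
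\end{proof}

\begin{thm}\label{continuity}
The function $\E_x$ extends continuously to $\R_{\geq0}^I$.
\end{thm}

\begin{proof}
By symmetry and bilinearity we may take $y_0'=y_0$. The first term of \eqref{energy} is linear in $t$, so only the second needs attention.

The Lefschetz decomposition $H^{3,\bullet}=\ker L\oplus LH^{1,\bullet}$ is orthogonal and stable under the $N_i$. Its projectors preserve $F$, since hard Lefschetz holds on $\gr^FH$. Let $\beta(t)$ be the component of $\alpha(t)$ in one of the two summands. It suffices to extend
\[
e(t)=\psi(\beta(t),u(t)),\qquad u(t)=N(t)^{-1}\beta(t).
\]

\emph{Step 1: one of $\pm e$ is convex.} The $N_i$ commute on $K$, so $N(t)\beta(\tau)=N(\tau)\beta(t)$ for all $t$ and $\tau$. Differentiating in the direction $\tau$ gives
\[
N(t)\dot u=\beta(\tau)-N(\tau)u,\qquad \ddot e=2\psi(N(t)\dot u,\dot u).
\]
Therefore $N(t)^2\dot u=N(t)\beta(\tau)-N(\tau)\beta(t)=0$. This says that $\dot u\in H^{3,1}$ is $N(t)$-primitive. On the $N(t)$-primitive part of our summand the form $\psi(N(t)\cdot,\cdot)$ is definite, with a sign independent of $t$. This proves the claim.

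\emph{Step 2: boundedness.} Fix $i\in I$, take $I_1=\{i\}$, and let all entries of $t^{(1)}$ and $t^{(2)}$ be $1$. Since $Z^\flat\in F_0$, we can choose $y_0\in F_1$ by \eqref{strict}. Changing $y_0$ changes $e$ only by a linear function. With this choice $\beta(t^{(1)})\in F_{-1}$ and $\beta(t^{(2)})\in F_1$. By Lemma \ref{scaling} with $j=1$, the function $e$ is bounded on the segment $t^{(1)}+\eps t^{(2)}$, $0<\eps\leq1$.

Thus, on the open simplex $|t|=1$, the convex function $\pm e$ is bounded along the segments from the barycenter towards the vertices. Their convex hull is the whole open simplex, so $\pm e$ is bounded above on it. A convex function that is bounded above on an open simplex extends continuously to the closed simplex \cite[Theorem 10.3]{Roc}. We conclude by homogeneity.
\end{proof}

\section{Comparison with characteristic zero}\label{sec:char0}

\begin{thm}\label{faces}
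Let $\xi$ be a geometric point of $\T$ of characteristic zero, and let $I_1=\{i:\xi\in D_i\}$. Then $\E_\xi$ is the restriction of $\E_x$ to $\R_{\geq0}^{I_1}$.
\end{thm}

\begin{proof}
Put $\T_1=\bigcap_{i\in I_1}D_i$. We may assume that $\xi$ lies over the generic point of $\T_1$. The general case follows by applying this one twice. Let $I_2=I\ohne I_1$, and take $t^{(1)}$ and $t^{(2)}$ rational. By Theorem \ref{continuity} it suffices to show that
\[
\E_x(t^{(1)}+\eps t^{(2)})\longrightarrow\E_\xi(t^{(1)})\qquad(\eps\to0).
\]

For $\sigma=(\sigma_i)_{i\in I_1}$, let $\Y_\sigma$ be the intersection of the corresponding $\Y_j$. It is semistable over $\T_1$, with parameters indexed by $I_2$. The complex $(K,d_2)$ is the direct sum over $\sigma$ of $U_\sigma$ tensored with the numerical weight complex of $\Y_\sigma$.

\emph{Step 1: specializing a solution.} In the complex at $\xi$, choose $y$ and $b$ with $dy=Z^\flat$ and $N_1y=db$. These equations are linear and Galois invariant. After averaging, the components of $y$ and $b$ are represented by cycles defined over the function field of $\T_1$.

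Take the closures of these cycles in the regular schemes $\Y_\sigma$, and apply $(-)^\flat$ on each $\Y_\sigma$. We obtain $y^\flat,b^\flat\in K$, with $(a_1,a_2)$ equal to $(1,0)$ and $(0,0)$ respectively. Both are killed by $d_2$ and by $N_2$.

By transversality, $(-)^\flat$ commutes with the restriction and Gysin maps that make up $d_1$. So the components of
\begin{equation}\label{errors}
Z^\flat-d_1y^\flat\qquad\text{and}\qquad N_1y^\flat-d_1b^\flat
\end{equation}
come from Chow classes on the $\Y_\sigma$ that are numerically trivial over $\xi$. By (F3) these classes are homologically trivial over $\xi$. By Lemma \ref{exact}, both elements \eqref{errors} are $d_2$-exact.

\emph{Step 2: correcting it.} Write $Z^\flat-d_1y^\flat=d_2y_2$, with $y_2$ in degree $a_1=0$. Then
\[
Z^\flat-d(y^\flat+y_2)=-d_1y_2
\]
is exact and lies in $F_{-1}$. By \eqref{strict} it equals $dy_3$ for some $y_3\in F_0$. We may therefore compute \eqref{energy} with
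\[
y_0=y^\flat+y_2+y_3\in y^\flat+F_0 .
\]
Since $N_2y^\flat=0$, we have $\alpha_2\in F_0H$. The cocycle $N_1y_0\in F_{-1}$ has leading term $N_1y^\flat$, which vanishes in $E_2=\gr^FH$ by Step 1. Hence $\alpha_1\in F_{-2}H$. Choose $y'$ and $y_0'$ for $W$ in the same way.

\emph{Step 3: the limit.} By Lemma \ref{scaling} with $j=0$, the second term of \eqref{energy} is $O(\eps)$. The first term tends to $\psi(N_1y_0,y_0')$, which equals $\psi(N_1y^\flat,y'^\flat)$ by \eqref{orth}. Intersection numbers are constant in the flat families $\Y_\sigma\to\T_1$. So the limit is $\psi(N_1y,y')=\E_\xi(t^{(1)})$.
\end{proof}

\begin{void}[A global model]\label{model}
After shrinking $S$, spread out $X\to S$ and the disjoint cycles $Z,W$ over an integral affine scheme $\mathcal U$, flat and of finite type over $\Z$. Compactify the family to a morphism of projective $\Z$-schemes.

We use the semistable alteration theorem of Adiprasito--Liu--Temkin \cite[Theorem 4.8]{ALT}. It states that a dominant morphism of integral schemes, of finite type over a quasi-excellent scheme of dimension at most three, becomes semistable after alterations of source and base. A prescribed proper closed subset can be included in the boundary. We include the locus above the complement of $\mathcal U$, and we ignore the boundary components that dominate the base. The construction passes through barycentric subdivisions, so the crossings are strict.

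The new base $\mathcal B$ is a priori a stack with finite stabilizers. Let $\mathcal B'\to\mathcal B$ be a smooth atlas. Over each strict localization of $\mathcal B'$ we have a family as in \ref{semistable}, carrying extensions of the pullbacks of $Z$ and $W$.

Cover $\mathcal B$ finitely by a scheme and apply \cite[Theorem 8.2]{dJ}. This gives a regular projective alteration $\cS\to\mathcal B$, with a strict normal crossing divisor $D$ containing the preimage of the boundary. We take $D$ so large that, over $(\cS\ohne D)_\Q$, each component of each fiber of the new family is an alteration of the corresponding fiber of $X$. Let $m$ be the total degree of these alterations.
\end{void}

\begin{proof}[Proof of Theorem \ref{local}(1) and (2)]
On an \'etale neighbourhood of $x\in\cS$, lift $\cS\to\mathcal B$ to a map $\lambda$ into $\mathcal B'$. The boundary equations of $\mathcal B'$ pull back to units times monomials in the $\pi_i$. Hence $t(\lambda\circ s)=Mt(s)$ for a fixed matrix $M$ with nonnegative integer entries.

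By Corollary \ref{formula}, the local height along $s$ is $\mu_x(t(s))$, where
\[
\mu_x(t)=\frac1m\Bigl(\sum_i c_i\,(Mt)_i-\E_{\lambda(x)}(Mt)\Bigr).
\]
This function is continuous on the closed cone by Theorem \ref{continuity}. It is unique, because monomial valuations realize all positive rational directions. Statement (2) follows from Theorem \ref{faces}, applied to $\lambda(\xi)$ and $\lambda(x)$.
\end{proof}

\section{The archimedean height pairing}\label{sec:arch}

Now let $Z$ be primitive and $W$ rationally equivalent to $Z$. Put $\phi(s)=\langle Z_s,W_s\rangle_\infty$. Then $\phi$ is minus the logarithm of the norm of a nowhere vanishing section of the biextension bundle. So $\phi$ is plurisubharmonic and $dd^c\phi=\omega$; see \cite[\S2]{GZ1}.

\begin{lem}\label{harnack}
Let $\Omega\subset\C^q$ be a bounded convex domain, and let $\Omega_1\Subset\Omega_2\Subset\Omega$ be convex subdomains. There is a constant $C$ such that, for every holomorphic map $\Omega\to S(\C)$, the pullback of $\phi$ satisfies
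\[
\sup_{\Omega_1}\Delta\phi\leq C\int_{\Omega_2}\Delta\phi .
\]
\end{lem}

\begin{proof}
Trivialize the local system of primitive cohomology over $\Omega$, with real fiber $H_\R$. Using the real symplectic group, move the Hodge filtration at a base point to a fixed position. Period maps are distance decreasing, so the resulting maps from $\Omega$ to the period domain form a normal family. Thus, on compact subsets of $\Omega$, the Hodge filtration has uniformly bounded derivatives, and the Hodge norms are uniformly equivalent to a fixed norm.

Lift the normal function to a map $\nu\colon\Omega\to H_\R$. By Hain's formula for $\omega$ \cite[Theorem 13.1]{Hain}, $\Delta\phi$ is comparable to $|d\nu|^2$. For every $c\in H_\R$, the image of $\nu-c$ in the Hodge bundle $\mathcal H/F^0$ is holomorphic. Moreover, $H_\R\to\mathcal H/F^0$ is an isomorphism on each fiber. The Cauchy estimates give
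\[
\sup_{\Omega_1}|d\nu|^2\leq C'\int_{\Omega_2}|\nu-c|^2 .
\]
Take $c$ to be the mean of $\nu$ over $\Omega_2$ and apply the Poincar\'e inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}(3)]
Choose coordinates $(\pi,z)$ on a neighbourhood of a closed unit polydisc centered at $x$. The local monodromy is unipotent, since the cohomology of $X$ is a summand of that of a semistable family. By the plurisubharmonic extension theorem \cite[Theorem 27]{BP}, $\phi$ is bounded above by an affine function of $t$.

\emph{Step 1: the maximum on tori.} For $0<r<1$, put
\[
M_r(t)=\sup\{\phi(\pi,z):|\pi_i|=e^{-t_i},\ |z|\leq r\}.
\]
This function is convex in $(t,\log r)$. Fix $t_0$ in the open cone. As $\theta\to\infty$, the quotients $(M_r(t_0+\theta t)-M_r(t_0))/\theta$ increase to a finite limit $\mu(t)$ on the closed cone. By convexity the limit does not depend on $t_0$ or $r$.

The function $\mu$ is convex and lower semicontinuous. It is therefore continuous on the simplex $|t|=1$ \cite[Theorem 10.2]{Roc}. By Dini's theorem, $M_r(t)=\mu(t)+o(|t|)$ uniformly on $t_0+\R^{I(x)}_{\geq0}$.

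\emph{Step 2: the pointwise estimate.} For $\pi$ with all $t_i\geq2$, consider
\[
\phi_\pi(\zeta,z)=\phi(\pi e^\zeta,z)-\mu(t)
\]
on the fixed domain $\Omega=\{|\operatorname{Re}\zeta_i|<1,\ |\operatorname{Im}\zeta_i|<5,\ |z|<1/2\}$. By Step 1, its supremum over $\Omega$ is $o(|t|)$. So is its supremum over the compact set
\[
C_0=\{\operatorname{Re}\zeta=0,\ |\operatorname{Im}\zeta_i|\leq4,\ |z|\leq1/4\}.
\]
By the compactness theorem for subharmonic functions, $\phi_\pi/|t|\to0$ in $L^1_{\mathrm{loc}}(\Omega)$. Hence the mass of $\Delta\phi_\pi$ on compact sets is $o(|t|)$. By Lemma \ref{harnack}, so is its supremum on compact sets. Green's formula now gives $\sup_{C_0}|\phi_\pi|=o(|t|)$. Thus $\phi=\mu(t)+o(|t|)$ near $x$.

\emph{Step 3: $\mu=\mu_x$.} Let $t$ be a positive integer vector, and choose an algebraic curve germ through $x$ of multiplicity $t$. By Nakayama's theorem \cite[\S4]{Nak}, the logarithmic slope $\mu(t)$ of $\phi$ along this germ is Beilinson's local index.

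On a strictly semistable model over the germ, an admissible lifting is homologically trivial on each component, by (F3). Its class in the cohomology of the whole special fiber is then a Hodge class of type $(2,2)$ and of weight less than four, so it vanishes. For such liftings Beilinson's index is the intersection number \cite[\S2]{Bei}, divided by the degree of the alteration. Thus $\mu(t)=\mu_x(t)$. Continuity and homogeneity finish the proof.
\end{proof}

\section{Comparison of the heights}\label{sec:global}

In this section we prove Theorem \ref{main}. Let $Z$ be primitive. After shrinking $S$, choose disjoint representatives $Z,W$ of its class, and apply Theorem \ref{local}. Put $\overline S=\cS_\Q$, regarded over its field of constants, and $U=\overline S\ohne D$.

\begin{void}
Let $\Sigma$ be the cone complex of $(\cS,D)$. It has one cone for each irreducible component of each intersection of components of $D$. Call a cone \textbf{horizontal} if the generic point $\xi$ of this stratum has characteristic zero.

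By Theorem \ref{local}(2), the functions $\mu_\xi$ glue to a continuous function on the subcomplex of horizontal cones. Extend it to a continuous homogeneous function $\mu$ on $\Sigma$.

For rational $0<\eps\leq1$, choose a rational piecewise linear function $\mu_\eps$ on a projective subdivision of $\Sigma$ with $|\mu-\mu_\eps|\leq\eps|t|$. It defines a $\Q$-Cartier divisor $B_\eps$ on a toroidal blow-up of $\cS$. The order of $B_\eps$ along a trait $s$ is $\mu_\eps(t(s))$. We use the same symbol for a divisor and for its pullback.
\end{void}

\begin{thm}\label{variation}
For every $\eps$ and $\delta$ there is a constant $c$ such that
\[
|h_Z(s)-h_{B_\eps}(s)|\leq2\eps\,h_D(s)+c
\]
for all $s\in U(\overline\Q)$ of degree at most $\delta$.
\end{thm}

\begin{proof}
We compare the terms of \eqref{global} with the local Weil functions of $B_\eps$. Let $g_{B_\eps}$ and $g_D$ be continuous Green functions. Theorem \ref{local}(3) and the compactness of $\cS(\C)$ give
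\begin{equation}\label{green}
|\phi-g_{B_\eps}|\leq2\eps g_D+O(1).
\end{equation}

Let $v$ be a finite place of the field of definition of $s$, above a prime $p$. Let $x$ be the reduction of $s$ at $v$, and let $t$ be its multiplicity. If the stratum containing $x$ is horizontal, then $\mu_x=\mu$ on its cone, so $|\mu_x(t)-\mu_\eps(t)|\leq\eps|t|$.

The remaining strata lie above finitely many primes. They contain only finitely many closed points of degree at most $\delta$. Let $x$ be one of these.

We claim that the face indexed by $I'=\{i:t_i>v(p)\}$ is horizontal. Otherwise, since its stratum is regular, $p$ would lie in the ideal $(\pi_i)_{i\in I'}$ of $\mathcal O_{\cS,x}$. This would force $v(p)\geq\min_{i\in I'}t_i$, a contradiction.

So $t$ is within distance $\#I(x)\cdot v(p)$ of a horizontal face. The function $\mu_x-\mu$ is continuous and homogeneous, and it vanishes on the horizontal faces by Theorem \ref{local}(2). Hence
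\[
|\mu_x(t)-\mu_\eps(t)|\leq2\eps|t|+C_{x,\eps}\,v(p).
\]
Now sum over all places with the weights of \eqref{global}. The terms $|t|$ and $g_D$ add up to $h_D(s)$. For each of the finitely many primes $p$, the terms $v(p)$ add up to at most $\log p$.
\end{proof}

\begin{cor}\label{silverman}
Let $S$ be a curve with generic point $\eta$, and let $h_S$ be attached to a divisor of degree one. On points of bounded degree, $h_Z(s)/h_S(s)$ tends to the geometric height $\langle Z_\eta,Z_\eta\rangle$ as $h_S(s)\to\infty$.
\end{cor}

\begin{proof}
As $\eps\to0$, the degree of $B_\eps$ on $\overline S$ tends to the sum of the local geometric heights. On a curve, the ratio of two Weil heights tends to the ratio of the degrees. Apply Theorem \ref{variation} and divide by the degree of the alteration.
\end{proof}

\begin{prop}\label{generic}
Suppose that $q=\dim S>0$ and $\omega^q\not\equiv0$. Then the inequality of Theorem \ref{main} holds on a dense open subset of $S$ that does not depend on $\delta$.
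\end{prop}

\begin{proof}
Put $E_\eps=B_\eps+2\eps D$, on the generic fiber. By \eqref{green}, the function $\phi$ defines a singular metric on $\mathcal O(E_\eps)$ whose local weights are bounded above. They are plurisubharmonic on $U(\C)$, so they extend plurisubharmonically across the boundary. The curvature is a positive current which equals $\omega$ on $U(\C)$. By Boucksom's theorem \cite[Theorem 1.2]{Bou},
\[
\vol(E_\eps)\geq\int_{U(\C)}\omega^q\eqqcolon v_0>0 .
\]

Choose a very ample divisor $A$ on $\overline S$ such that $A-D$ is ample. There is a constant $C$, independent of $\eps$, with $E_\eps\leq CD$. Restricting successively to general members of $|A|$ gives, for rational $\theta>0$,
\[
\vol(E_\eps-\theta A)\geq\vol(E_\eps)-q\,\theta\,C^{q-1}A^q .
\]
Fix $\theta$ with $q\theta C^{q-1}A^q<v_0$, and then fix $\eps\leq\theta/8$. The divisor $E_\eps-\theta A$ is big, so its height is bounded below on a dense open set. On that set, Theorem \ref{variation} gives
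\[
h_Z\geq h_{E_\eps}-4\eps h_D-O_\delta(1)\geq\tfrac\theta2\,h_A-O_\delta(1)
\]
for points of degree at most $\delta$.

Finally, $h_A$ dominates a positive multiple of the pullback of $h_S$, up to a constant. Each point of a dense open subset of $S$ lifts to our open set over an extension of bounded degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $S'\subset S_{\overline\Q}$ be an irreducible closed subvariety of positive dimension meeting $S^\amp$. By \ref{ample}, Proposition \ref{generic} applies to the smooth locus of $S'$. So the inequality holds on a dense open subset of $S'$. Noetherian induction covers $S^\amp(\overline\Q)$ by finitely many such subsets and finitely many points. This proves the theorem. Corollary \ref{northcott} follows from Northcott's theorem for $h_S$.
\end{proof}

\begin{rem}\label{uniform}
The bound on the degree was used only to limit the number of functions $\mu_x$ above the bad primes. These could vary along a stratum, because N\'eron--Severi groups jump.

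Suppose that (F3) holds in the finitely many characteristics concerned. Then the equations $dy=Z^\flat$ and $N(t)y=db$ at the generic point of a stratum hold in cohomology, so they specialize to all points of that stratum. In that case there are only finitely many functions $\mu_x$, and $c_\delta$ can be taken independent of $\delta$.
\end{rem}

\section{Comparison of nearby cycles}\label{sec:nearby}

It remains to prove Propositions \ref{complex} and \ref{comparison}. Numerical classes do not form a sheaf theory. We therefore establish the required identities on a universal toric model over $\C$, where they become identities between algebraic correspondences. We then pull them back to $Y$.

\begin{void}[The universal model]
We may assume $I\neq\emptyset$, the other case being trivial. Put $J=\bigsqcup J_i$. For $t\in\Z_{>0}^I$ let
\[
A_t=\Bigl\{\prod\nolimits_{j\in J_i}x_j=\varpi^{t_i}\quad(i\in I)\Bigr\}\subset\mathbb A^J\times\mathbb A^1_\varpi,\qquad T=\ker(\mathbb G_m^J\to\mathbb G_m^I).
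\]
The fiber $A_0$ over $\varpi=0$ does not depend on $t$. Its $T$-orbit closures are the coordinate subspaces $A_\sigma$.

The variety $A_t$ is the toric variety of the cone over a product of dilated simplices. This polytope has a projective unimodular triangulation \cite[\S3]{ALT}. We obtain a projective toric resolution $p\colon A'\to A_t$ whose special fiber $A_0'$ is a reduced strict normal crossing divisor. All of this is defined over $\Z$.

Let $s$ be a trait of multiplicity $t$, with uniformizer $\varpi$. The line bundles $\mathcal O(\Y_j)$ and their canonical sections define a smooth map from $\X\times_\T\Spec R$ to $[A_t/T]\times_{\mathbb A^1}\Spec R$. Let $\X'$ be the pullback of $A'$, and let $Y'$ be its special fiber. Then $\X'$ is strictly semistable.

On special fibers we have a smooth map $Y\to[A_0/T]$. Each orbit closure $O$ in $A_0$ or $A_0'$ pulls back to a smooth projective scheme $Y_O$, which is a stratum of $Y$ or of $Y'$.
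\end{void}

We work with mixed Hodge modules on the complex stack $[A_0/T]$; see \cite{Sai,Tub}. This stack has dimension zero, so $\Q_{A_0}$ and the nearby cycles are perverse without a shift. Write $\Q_O$ for the direct image on $A_0$ of the constant module on $O$. Let $\mathcal D$ be the triangulated category generated by all $\Q_O(j)$.

\begin{lem}\label{functor}
There is a cohomological functor $\HH$ from $\mathcal D$ to $\Q$-vector spaces with
\[
\HH(\Q_O(j)[m])=\begin{cases}\Num^j(Y_O)&\text{if }m=2j,\\0&\text{otherwise.}\end{cases}
\]
It takes pullbacks, pushforwards and multiplication by equivariant Chern classes to the corresponding operations on numerical classes.
\end{lem}

\begin{proof}
Let $\mathcal P$ be the additive category generated by the objects $\Q_O(j)[2j]$. Morphisms from $\Q_O$ to twists and shifts of $\Q_{O'}$ are given by the equivariant absolute Hodge Borel--Moore homology of $O\times_{A_0}O'$.

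The fibers of $O\to A_0$ and $O'\to A_0$ have Bia\l ynicki-Birula pavings by affine spaces, stable under the isotropy tori. So $O\times_{A_0}O'$ is filtered by affine space bundles over $T$-orbits. It follows that its equivariant Borel--Moore homology is even, pure of Tate type, and equal to its equivariant Chow group. This Chow group does not depend on the ground field.

Consequently $\Hom(P,P'[m])=0$ for $P,P'\in\mathcal P$ and $m>0$. Moreover, the morphisms of $\mathcal P$ are exactly the equivariant Chow correspondences over $A_0$, composed by convolution as in \cite{CH}. Specialize them to the residue field at $x$ and pull them back along the smooth map $Y\to[A_0/T]$. We get an additive functor on $\mathcal P$ with values $\Num^j(Y_O)$.

By the vanishing just proved and \cite[Theorem 4.3.2]{Bon}, $\mathcal D$ has a bounded weight structure whose heart consists of retracts of objects of $\mathcal P$. Define $\HH$ by applying our additive functor to the weight complex \cite[\S3]{Bon} and taking cohomology in degree zero.
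\end{proof}

\begin{proof}[Proof of Proposition \ref{complex}]
Let $\Psi_i$ be the nearby cycles of the function $\prod_{j\in J_i}x_j$, with monodromy logarithm $N_i$. Put $\Psi=\boxtimes_i\Psi_i$. The standard description of semistable nearby cycles gives
\[
\gr^W_a\Psi=\bigoplus_\sigma U_\sigma^a\otimes\Q_{A_\sigma}\bigl(-\tfrac{a+|\sigma|}2\bigr)[-|\sigma|].
\]
For each factor, the connecting morphism $\gr_a^W\to\gr^W_{a-1}[1]$ is the usual signed sum of restriction and Gysin maps. For $\Psi$ it is the sum of these over the factors, with Koszul signs. Applying $\HH$ gives $K$ and the $d_i$. The spectral sequence of $W$ for $\HH$ has a single row, so
\begin{equation}\label{HK}
H^{m,a}=\HH\bigl(\Psi(\tfrac{m+a}2)[m]\bigr)\qquad(m+a\text{ even}).
\end{equation}
The self-duality of $\Psi$ gives $\psi$ and the adjointness of the $d_i$.

By Saito's theory \cite[\S5.2]{Sai}, each $\gr^W\Psi_i$ is polarized with respect to $N_i$. So the exterior product is polarized with respect to $(N_i)_i$. Thus the form induced on each primitive summand is a positive multiple of the canonical polarization of $\Q_{A_\sigma}$. The resulting signs depend only on the indices. Positivity of $K$ therefore amounts to the Hodge--Riemann relations for the groups $\Num^\bullet(Y_\sigma)$, which hold by (F1). Rescaling the $N_i$ by positive numbers and restricting to the diagonal $\mathfrak{sl}_2$ preserves polarizations. This gives the statement for $N(t)$.
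\end{proof}

\begin{void}
Let $\Upsilon$ be the dualizing complex of $[A_0/T]$. There are mutually dual exact sequences of mixed Hodge modules, up to a twist,
\begin{equation}\label{coarse}
0\to\Q_{A_0}\to\Psi\to\Phi\to0,\qquad 0\to\Phi^\vee\to\Psi(-1)\to\Upsilon(-1)\to0 .
\end{equation}
On graded pieces, $\Q_{A_0}$ corresponds to the socles of the $U_\sigma$, and $\Upsilon$ to their one-dimensional top quotients.

As in \eqref{HK}, the functor $\HH$ of each of these modules is computed by the corresponding subcomplex or quotient complex of $K$. The sequences \eqref{coarse} give short exact sequences of complexes.
\end{void}

\begin{proof}[Proof of Proposition \ref{comparison}]
The variety $A_t$ is the fiber product over $\mathbb A^1$ of ramified base changes, of orders $t_i$, of the standard semistable families. By the K\"unneth formula its nearby cycles are $\Psi$, with monodromy logarithm $N(t)$.

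Let $\Psi'$ be the nearby cycles of $A'$, with monodromy logarithm $N'$. Since $p$ is proper and is an isomorphism away from the special fiber, $(p_*\Psi',N')=(\Psi,N(t))$. This identification is compatible with the maps from the constant sheaves. Together with \eqref{HK} it proves (1).

Let $\iota$ be the inclusion of $A_0'$ in $A'$, and let $\Upsilon'=\iota^!\Q(1)[2]$ be the dualizing complex of $[A_0'/T]$. There is an exact sequence
\[
0\to\Q_{A_0'}\to\Psi'\xrightarrow{N'}\Psi'(-1)\to\Upsilon'(-1)\to0 .
\]
Up to sign, its Yoneda class is the natural morphism $\gamma\colon\iota^!\Q\to\iota^*\Q$. Indeed, the cone of $\gamma$ is the two-term complex given by $N'$. Put $\Phi'=p_*\im N'$. We obtain triangles
\begin{equation}\label{fine}
p_*\Q_{A_0'}\to\Psi\to\Phi'\xrightarrow{\ \partial\ },\qquad \Phi'\to\Psi(-1)\to p_*\Upsilon'(-1)\xrightarrow{\ \partial'\ },
\end{equation}
with $\partial\partial'=\pm\gamma$.

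Consider the pullback $\Q_{A_0}\to p_*\Q_{A_0'}$ and the pushforward $p_*\Upsilon'\to\Upsilon$. They are compatible with the maps to and from $\Psi$. This can be checked on the open orbits, since $\Hom(\Q_{A_0},\Psi)=\Q$ and, dually, $\Hom(\Psi,\Upsilon)=\Q$. They therefore extend to morphisms of triangles between \eqref{coarse} and \eqref{fine}, giving
\[
\Phi\to\Phi'\to\Phi^\vee .
\]
The composite is the map induced by $N(t)$, because $\Psi\to\Phi$ is surjective and $\Phi^\vee\to\Psi(-1)$ is injective.

Let $Y_e'$ be the components of $Y'$. The \v Cech resolution shows that $\HH(p_*\Q_{A_0'}(2)[4])$ is a subspace of $\bigoplus_e\Num^2(Y_e')$. Dually, $\HH(p_*\Upsilon'(1)[2])$ is a quotient of $\bigoplus_e\Num^1(Y_e')$. In these terms $\gamma$ pushes a vertical cycle into $\X'$ and restricts it to the components.

Now let $y$ be as in (2). It defines a class in $\HH(\Phi(2)[3])$ with boundary $Z^\flat$. Let $y_1$ be its image in $\HH(\Phi'(2)[3])$. The image of $y_1$ in $\HH(\Psi(1)[3])$ is $[N(t)y]=0$. Hence $y_1=\partial'V_1$ for some vertical cycle $V_1$, and
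\[
\pm\gamma V_1=\partial y_1=(\rho^*Z)^\flat .
\]
With $V=\pm V_1$, the class $\rho^*Z-V$ is numerically trivial on every $Y_e'$. That is, it is admissible.

Finally, let $\overline V\in\HH(\Upsilon(1)[2])$ be the pushforward of $V_1$. Its boundary in $\HH(\Phi^\vee(2)[3])$ is the image of $y_1$, which is the class of $N(t)y$. By the second sequence of \eqref{coarse}, $\overline V$ therefore has a lift $b\in K^{2,0}$ with $db=N(t)y$. The components of $b$ with $|\sigma|=0$ represent $\overline V$, and these are the only components that pair with $W^\flat$. The projection formula gives
\[
V_1\cdot\rho^*W=\overline V\cdot W=\pm\psi(b,W^\flat)=\pm\psi(b,dy')=\pm\psi(N(t)y,y').
\]
Each sign here is fixed by the conventions for cones and duality.
\end{proof}

\end{document}
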